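\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newtheorem{dfn}[ex]{Definition}
\newtheorem{rem}[ex]{Remark}
\newtheorem{prop}[ex]{Proposition}
\newtheorem{lem}[ex]{Lemma}
\newtheorem{thm}[ex]{Theorem}
\newtheorem{cor}[ex]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{qu}{Question}
\newenvironment{prf}{\begin{proof}[{\bf Proof}]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\qMZ}{\mathrm q\mathcal{MZ}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\eps}{\varepsilon}

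\begin{document}
\title{\bf The absolute Galois group acts on\\ the ring of integral brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brackets are generating series of polynomially weighted sums over partitions. For every prime $p$ we construct an action of $\Gal(\overline\Q/\Q)$ by ring automorphisms on the $\Z_p$-span of the admissible brackets with integer-valued weights. On modular forms it is given by the diamond operators. On the whole ring it is non-abelian, and it cuts out the same field as the action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. Modulo any power of $p$, the ring is a pro-\'etale Galois cover whose group is the Galois group of this field over $\Q(\mu_{2p})$. The proof reads a partition as a linear combination of paths from $0$ to $1$, and uses the conjugation of partitions to show that the relations between brackets form a mixed Tate motive.
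\end{abstract}
\tableofcontents

\section{Introduction}

For integers $s_1,\dots,s_l\geq1$ the \emph{bracket} of weight $s_1+\dots+s_l$ and length $l$ is the $q$-series
\[
[s_1,\dots,s_l]=\sum_{\substack{u_1>\dots>u_l>0\\ v_1,\dots,v_l>0}}
\frac{v_1^{s_1-1}\cdots v_l^{s_l-1}}{(s_1-1)!\cdots(s_l-1)!}\,q^{u_1v_1+\dots+u_lv_l}.
\]
The sum runs over the partitions $\lambda$ with distinct parts $u_i$ of multiplicities $v_i$, and we write $|\lambda|=\sum u_iv_i$. The brackets span an algebra $\mathcal{MD}$, introduced in \cite{BK}. By \cite{HMW} it equals the algebra $\mathcal{BD}$ of bi-brackets from \cite{B}. The \emph{admissible} brackets, those with $s_1\geq2$, span together with $1$ a subalgebra $\qMZ$, and $\mathcal{MD}$ is the polynomial ring in $[1]$ over it \cite{BK}. The algebra $\qMZ$ contains the quasi-modular forms, which are generated by
\[
\widetilde G_k=\beta_k+[k],\qquad \beta_k=-\frac{B_k}{2\,k!}\qquad(k\geq 2\text{ even}).
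\]
It has a natural integral form, the ring $R\subset\Z[[q]]$ spanned by $1$ and the \emph{integral brackets}
\begin{equation}\label{eq:intbr}
\sum_{\substack{u_1>\dots>u_l>0\\ v_1,\dots,v_l>0}}\binom{v_1}{k_1}\cdots\binom{v_l}{k_l}\,q^{u_1v_1+\dots+u_lv_l}
\qquad(k_1\geq1,\ k_2,\dots,k_l\geq0).
\end{equation}
For a prime $p$ we put $R_p=R\otimes\Z_p\subset\Z_p[[q]]$.

The $p$-adic theory of modular forms rests on a symmetry. The group $\Z_p^\times$ acts on $p$-integral sums of modular forms of different weights by the diamond operators $\sum f_k\mapsto\sum d^kf_k$, and modulo powers of $p$ this is the Galois action of the Igusa tower \cite{K}. Multiple zeta values, which are the limits of admissible brackets as $q\to1$, are governed by a much larger group. They are periods of the fundamental groupoid of $X=\mathbb P^1\setminus\{0,1,\infty\}$, whose pro-$p$ completion carries Ihara's non-abelian action of $G_\Q=\Gal(\overline\Q/\Q)$. Since brackets contain both theories, one is led to the following.

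\begin{qu}
\emph{Does the Galois group act on the $q$-series themselves, in a way that contains both the diamond operators and Ihara's representation?}
\end{qu}

We show that it does. Let $a$ and $c$ be the standard loops around $0$ and $1$, and identify paths from $0$ to $1$ with loops by means of the straight path. We attach to a partition a linear combination of paths and sum over all partitions:
\begin{equation}\label{eq:g}
g=\sum_\lambda q^{|\lambda|}\;a^{v_1}(1-c)\,a^{v_2}(1-c)\cdots a^{v_l}(1-c).
\end{equation}
The elements of $R_p$ are exactly the series $\langle g,w\rangle$, where $w$ is a $\Z_p$-valued unipotent function on paths that is invariant under the local monodromy at both ends (Section~\ref{sec:gen}). An element $\sigma\in G_\Q$ acts on paths through the $p$-adic cyclotomic character $\chi(\sigma)$ and a pro-$p$ word $f_\sigma(a,c)$. Let $\Omega_p$ be the fixed field of the kernel of this action. It is a pro-$p$ extension of $\Q(\mu_{p})$, unramified outside $p$ \cite{I1}. For odd regular $p$ it is the largest such extension, by \cite{Sh} and \cite{Br}.

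\begin{thmx}\label{thm:A}
Let $p$ be any prime.
\begin{enumerate}[i)]
\item For $F=\langle g,w\rangle\in R_p$ and $\sigma\in G_\Q$, the series $F|\sigma=\langle\sigma g,w\rangle$ depends only on $F$. This defines a right action of $G_\Q$ on $R_p$ by $\Z_p$-algebra automorphisms.
\item The action preserves the weight filtration and is given by $\chi^k$ on its $k$-th graded piece. A quasi-modular form of weight $k$ is multiplied by $\chi^k$.
\item The kernel of the action is $\Gal(\overline\Q/\Omega_p)$.
\end{enumerate}
\end{thmx}

The main point in i) is that $\sigma$ respects \emph{all} linear relations between brackets, although no generating set of these relations is known. The second theorem describes the integral structure of the action. It gives a non-abelian analogue of the Igusa tower.

\begin{thmx}\label{thm:B}
Let $\Pi=\Gal(\Omega_p/\Q(\mu_{2p}))$ and $S=R/p^eR$ with $e\geq1$. For every open normal subgroup $U\subset\Pi$, the ring $S^U$ is a finite \'etale Galois extension of $S^\Pi$ with group $\Pi/U$. Consequently
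\[
S\otimes_{S^\Pi}S\longrightarrow C(\Pi,S),\qquad F\otimes F'\longmapsto\big(\sigma\mapsto F\cdot(F'|\sigma)\big)
\]
is an isomorphism onto the ring of locally constant functions from $\Pi$ to $S$.
\end{thmx}

For odd regular $p$, the group of this cover is thus the Galois group of the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$.

The closest earlier results are the following. Bachmann and Tasaka \cite{BT} expressed the Fourier expansion of multiple Eisenstein series through Goncharov's coproduct. Our Theorem~\ref{thm:limit} is a form of this connection in terms of paths, valid for all admissible indices. Bachmann and Kanno \cite{BKa} proved that multiple Eisenstein series with entries $\geq2$ are graded by weight. We need the corresponding fact with entries $1$ allowed, and obtain it on the way. Bachmann and Burmester \cite{BB} constructed a coaction over $\Q$ on the algebra of \emph{formal} multiple Eisenstein series, which is defined by generators and relations. Our theorems concern actual $q$-series and their integral structure. The idea of studying the stuffle product on the group algebra of $\pi_1(X)$ is due to Deligne and Terasoma and was developed by Enriquez and Furusho \cite{EF}. The degeneration of $q$-difference equations to differential equations, which we use, is studied in general by Sauloy \cite{Sa}.

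We do not determine the relations between brackets, and we do not prove that the action respects all congruences between $q$-expansions; see Remark~\ref{rem:open}.

\medskip
{\bf Content of this paper}: In Section~\ref{sec:gen} we write $g$ as an infinite product. In Section~\ref{sec:limit} we compute a limit of this product as $q\to1$ along a horocycle, and find the Betti--de Rham comparison map of $X$. In Section~\ref{sec:galois} we deduce the existence of the Galois action. Section~\ref{sec:cover} contains the proof of Theorem~\ref{thm:B} and the computation of the kernel.

\section{Brackets and their generating series}\label{sec:gen}

For a commutative ring $\Lambda$ put
\[
\A_\Lambda=\Lambda\langle\langle t,y\rangle\rangle,\qquad a=1+t,\qquad c=1-y .
\]
This is the completed group algebra of the free group on $a$ and $c$. If $\Lambda\supset\Q$ we put $x=\log a$, so that $\A_\Lambda=\Lambda\langle\langle x,y\rangle\rangle$ and $\A_\Lambda t=\A_\Lambda x$. The \emph{length} of a word is its number of letters $y$.

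\begin{dfn}
Let $\M_\Lambda=\A_\Lambda/(y\A_\Lambda+\A_\Lambda t)$. We denote by $\Fil_kH_\Lambda$ the module of linear forms on $\M_\Lambda$ that vanish in degrees $>k$, and put $H_\Lambda=\bigcup_k\Fil_kH_\Lambda$. For $w\in H_\Lambda$ we write $[w]=\langle g,w\rangle\in\Lambda[[q]]$, with $g$ as in \eqref{eq:g}.
\end{dfn}

A topological basis of $\M_\Lambda$ consists of $1$ and the words that begin with $t$ and end with $y$. The coefficient of $t^{k_1}y\cdots t^{k_l}y$ in $g$ is \eqref{eq:intbr}, and hence $R=[H_\Z]$ and $R_p=[H_{\Z_p}]$. In the letters $x,y$ we have
\[
g=\sum_{l\geq0}\ \sum_{s_1,\dots,s_l\geq1}[s_1,\dots,s_l]\;x^{s_1-1}y\cdots x^{s_l-1}y,
\]
and hence $\qMZ=[H_\Q]$. The \emph{weight filtration} on these spaces is the image of $\Fil_\bullet H$. For $\Lambda\supset\Q$ we grade $H_\Lambda$ by the degree in $x,y$.

\begin{lem}\label{lem:ring}
We have $\Fil_kR\cdot\Fil_{k'}R\subset\Fil_{k+k'}R$. In particular $R$ is a ring.
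\end{lem}

\begin{prf}
The module $\Fil_kR$ is spanned by $1$ and the sums $\sum_\lambda P_1(v_1)\cdots P_l(v_l)q^{|\lambda|}$, where the $P_i$ are integer-valued polynomials with $P_1(0)=0$ and $\sum(1+\deg P_i)\leq k$. Multiply two such sums and order their parts. When two parts coincide, their polynomials $P,Q$ are replaced by
\[
(P\diamond Q)(v)=\sum_{i=0}^{v}P(i)Q(v-i)-P(0)Q(v)-P(v)Q(0).
\]
This is an integer-valued polynomial of degree at most $\deg P+\deg Q+1$, with value $-P(0)Q(0)$ at $0$. So the polynomial attached to the largest part still vanishes at $0$.
\end{prf}

We refine $g$ by recording the largest part:
\[
\Psi(T)=\sum_\lambda T^{u_1}q^{|\lambda|}\,a^{v_1}y\cdots a^{v_l}y,\qquad \Psi(1)=g .
\]
The empty partition contributes $1$. The next lemma is a form of the partition relation of \cite{B}.

\begin{lem}\label{lem:prod}
Modulo the left ideal $\A t$ we have, for all $M\geq1$,
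\[
g\equiv\prod_{m=1}^{M}a\Big(1+\frac{q^m}{1-q^m}\,y\Big)\cdot\Psi(q^M),
\qquad\text{and hence}\qquad
g\equiv\prod_{m=1}^\infty a\,\frac{1-c\,q^m}{1-q^m}.
\]
The factors are ordered from left to right. For $|q|<1$ the partial products converge coefficientwise in $\A_\C/\A_\C t$.
\end{lem}

\begin{prf}
The conjugate of $\lambda$ has the parts $m_i=v_1+\dots+v_i$ with multiplicities $u_i-u_{i+1}$, where $u_{l+1}=0$. These multiplicities add up to $u_1$. Summing over them gives
\[
\Psi(T)=\sum_{0<m_1<\dots<m_l}\ \prod_{i=1}^l\frac{Tq^{m_i}}{1-Tq^{m_i}}\;a^{m_1}y\,a^{m_2-m_1}y\cdots a^{m_l-m_{l-1}}y .
\]
Separating the terms with $m_1=1$ we get $\Psi(T)=-t+a\big(1+\frac{Tq}{1-Tq}\,y\big)\Psi(Tq)$. Now iterate, and use $\Psi(q^M)\to1$.
\end{prf}

\section{A limit formula}\label{sec:limit}

Put $\omega(s)=1/(e^s-1)$. On $\operatorname{Re}s>0$ let $K(s)\in\A_\C$ be the solution of
\begin{equation}\label{eq:KZ}
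K'(s)=-\big(x+\omega(s)y\big)K(s)
\end{equation}
for which $K(s)e^{sx}$ is a power series in $T=e^{-s}$ with constant term $1$. In the variable $T$ this is the Knizhnik--Zamolodchikov equation $dK=\big(x\frac{dT}{T}+y\frac{dT}{1-T}\big)K$. We use three standard properties of $K$. First,
\begin{equation}\label{eq:Li}
K(s)\equiv\sum_{s_1,\dots,s_l}\ \sum_{u_1>\dots>u_l>0}\frac{T^{u_1}}{u_1^{s_1}\cdots u_l^{s_l}}\;x^{s_1-1}y\cdots x^{s_l-1}y\pmod{\A_\C x}.
\end{equation}
Second and third,
\begin{equation}\label{eq:local}
K(s+2\pi i)=K(s)e^{-2\pi ix},\qquad K(s)=h(s)\,s^{-y}\,\Phi\quad(|s|<2\pi).
\end{equation}
Here $h$ is holomorphic on the disc $|s|<2\pi$ with $h(0)=1$, the power $s^{-y}$ is the principal one, and $\Phi$ is the Drinfeld associator. For $s_1\geq2$ its coefficient of $x^{s_1-1}y\cdots x^{s_l-1}y$ is $\zeta(s_1,\dots,s_l)$, and its part of length $0$ is $1$.

\begin{dfn}
Let $\iota$ be the continuous automorphism of $\A_\C$ with
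\[
\iota(a)=e^{2\pi ix},\qquad \iota(c)=\Phi^{-1}e^{-2\pi iy}\Phi,
\]
and put $\comp(m)=\Phi\,\iota(m)$. This map preserves $y\A_\C$ and $\A_\C x$. It therefore induces a linear automorphism of $\M_\C$, whose transpose $\comp^*$ is an automorphism of each $\Fil_kH_\C$. For $\eps\in\C^\times$ let $\rho_\eps$ be the automorphism $x\mapsto\eps x$, $y\mapsto\eps y$ of $\A_\C$.
\end{dfn}

\begin{thm}\label{thm:limit}
Let $\operatorname{Im}\tau>0$ and $q=e^{2\pi i\tau}$. For an integer $n$ put $\eps=2\pi i/(\tau+n)$ and $q_n=e^{-\eps}$. Then, coefficientwise in $\M_\C$,
\[
\lim_{n\to\infty}\rho_\eps\,g(q_n)=\comp\big(g(q)\big).
\]
\end{thm}

By Lemma~\ref{lem:prod}, the left-hand side is a discretisation of \eqref{eq:KZ} along the points $s=m\eps$. These points pass close to each pole $2\pi ik$. We will see that the error made at the $k$-th pole produces the $k$-th factor of the same product for $g(q)$.

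\begin{prf}
Fix $N$ and work in the finite-dimensional quotient of $\A_\C$ by the words of degree $>N$. For a small $\delta>0$ put
\[
L=\lfloor n^\delta\rfloor,\qquad J=\lfloor\sqrt n\rfloor,\qquad M=Ln+\lfloor n/2\rfloor .
\]
The letter $C$ denotes constants that depend only on $N$. Implied constants may also depend on $\tau$ and $\delta$. We write $Y\approx Y'$ if $Y-Y'=O(L^Cn^{-1/2})$, and we take $\delta$ so small that all these errors tend to $0$. Note that $\log n=O(L)$. By nilpotence, a product of $O(L)$ elements of size $O(L^C)$ with constant term $1$ again has size $O(L^C)$, and $\approx$ is compatible with such products.

Put
\[
A_m=e^{\eps x}\big(1+\eps\,\omega(m\eps)y\big),\qquad
E(m,m')=K(m\eps)^{-1}A_{m+1}\cdots A_{m'}\,K(m'\eps).
\]
By Lemma~\ref{lem:prod} we have, modulo $\A_\C x$,
\begin{equation}\label{eq:three}
\rho_\eps g(q_n)\equiv\big(A_1\cdots A_J\,K(J\eps)\big)\cdot E(J,M)\cdot\big(K(M\eps)^{-1}\rho_\eps\Psi(q_n^M)\big),
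\end{equation}
where $\Psi$ is formed with $q_n$.

For $1\leq m\leq M$ write $m=kn+j$ with $0\leq k\leq L$ and $|j|\leq n/2$. Then
\[
m\eps=2\pi ik+z,\qquad z=\eps(j-k\tau),\qquad \frac{|j|+k}{n}\ll|z|\leq\pi+o(1).
\]
By \eqref{eq:local} it follows that
\begin{equation}\label{eq:near}
K(m\eps)=h(z)z^{-y}\Phi e^{-2\pi ikx},\qquad K(m\eps)^{\pm1}=O(L^C),\qquad
A_m=1+\frac{y}{j-k\tau}+O\Big(\frac1n\Big).
\end{equation}

\emph{Step 1: away from the poles.} Let $|j|\geq J$. On the segment from $(m-1)\eps$ to $m\eps$, equation \eqref{eq:KZ} gives $K''=O(L^Cn^2/j^2)$. Also $A_m=1+\eps(x+\omega(m\eps)y)+O(1/j^2)$. By Taylor's formula, $E(m-1,m)=1+O(L^C/j^2)$. Since $\sum_{j\geq J}j^{-2}=O(n^{-1/2})$, we obtain
\[
E\big(kn+J,(k+1)n-J\big)\approx1\quad(0\leq k<L),\qquad E(Ln+J,M)\approx1 .
\]

\emph{Step 2: near the poles.} Let $1\leq k\leq L$. We have $\sum_{|j|\leq J}|j-k\tau|^{-1}=O(\log n)$. Hence \eqref{eq:near} and the product formula for the sine give
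\[
A_{kn-J+1}\cdots A_{kn+J}\approx\prod_{-J<j\leq J}\Big(1+\frac y{j-k\tau}\Big)
\approx\frac{\sin\pi(k\tau-y)}{\sin\pi k\tau}
=e^{\pi iy}\,\frac{1-e^{-2\pi iy}q^k}{1-q^k}.
\]
In the middle step the omitted factors, paired as $\pm j$, contribute $1+O(k/J)$.

The end points $z_\pm=\eps(\pm J-k\tau)$ lie in the right half-plane. They satisfy $h(z_\pm)\approx1$ and $\log z_+-\log z_-=\pi i+O(k/J)$. Thus $z_-^{y}z_+^{-y}\approx e^{-\pi iy}$, and \eqref{eq:near} gives
\[
E(kn-J,kn+J)\approx e^{2\pi ikx}\,\Phi^{-1}\frac{1-e^{-2\pi iy}q^k}{1-q^k}\,\Phi\,e^{-2\pi ikx}
=\iota\Big(a^k\,\frac{1-cq^k}{1-q^k}\,a^{-k}\Big).
\]
Together with Step 1 this shows
\begin{equation}\label{eq:middle}
E(J,M)\approx\iota\Big(\prod_{k=1}^La\,\frac{1-cq^k}{1-q^k}\cdot a^{-L}\Big).
\end{equation}
For the pole $k=0$ the same estimate gives
\begin{equation}\label{eq:first}
A_1\cdots A_J\,K(J\eps)\approx\prod_{j=1}^J\Big(1+\frac yj\Big)(J\eps)^{-y}\,\Phi\equiv\Phi\pmod{y\A_\C}.
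\end{equation}

\emph{Step 3: the tail.} We claim that
\begin{equation}\label{eq:tail}
\rho_\eps\Psi(T)\approx K(M\eps)\pmod{\A_\C x},\qquad\text{where } T=q_n^M=e^{-M\eps}.
\end{equation}
We have $T\to-1$. Since $\operatorname{Re}\eps\asymp n^{-2}$, we also have $|T|\leq e^{-\gamma L/n}$ for some $\gamma>0$. The coefficient of $x^{s_1-1}y\cdots x^{s_l-1}y$ on the left of \eqref{eq:tail} is $\sum_{u\geq1}b_uT^u$, where
\[
b_u=\sum_{u=u_1>\dots>u_l>0}\ \prod_{i=1}^l\varphi_{s_i}(u_i),\qquad
\varphi_s(u)=\eps^s\sum_{v>0}\frac{v^{s-1}}{(s-1)!}\,e^{-uv\eps}.
\]
By \eqref{eq:Li}, the coefficient on the right is $\sum b^0_uT^u$, where $b_u^0$ is formed with $u^{-s}$ in place of $\varphi_s(u)$. Trivially $\varphi_s(u)=O(n^s)$, so both $b_u$ and $b_u^0$ are $O(n^Nu^N)$. The terms with $u>n/2$ therefore contribute $O(n^{2N+1}e^{-\gamma L/4})$, which is negligible.

Now let $u\leq n/2$. We have $\varphi_s(u)-u^{-s}=\eps^sh_s(u\eps)$ with $h_s$ holomorphic on $|z|<2\pi$. This difference is therefore $O(1/n)$, and its increments in $u$ are $O(1/n^2)$. Write $b_u=\varphi_{s_1}(u)S_u$ and $b^0_u=u^{-s_1}S^0_u$. Here $S_u$ and $S_u^0$ are the sums over $u'<u$ of the terms $b_{u'}$ and $b^0_{u'}$ belonging to the index $(s_2,\dots,s_l)$; for $l=1$ they equal $1$. Then
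\[
d_u:=b_u-b_u^0=\big(\varphi_{s_1}(u)-u^{-s_1}\big)S_u+u^{-s_1}\big(S_u-S_u^0\big),
\]
and induction on $l$ gives
\[
b_u=O\Big(\frac{L^C}u\Big),\qquad d_u=O\Big(\frac{L^C}n\Big),\qquad d_{u+1}-d_u=O\Big(\frac{L^C}{nu}\Big).
\]
The partial sums of $\sum T^u$ are bounded because $T\to-1$. Summation by parts gives $\sum_{u\leq n/2}d_uT^u=O(L^C/n)$, which proves \eqref{eq:tail}.

Finally, insert \eqref{eq:middle}, \eqref{eq:first} and \eqref{eq:tail} into \eqref{eq:three}. In $\M_\C$ we obtain
\[
\rho_\eps g(q_n)\approx\comp\Big(\prod_{k=1}^La\,\frac{1-cq^k}{1-q^k}\Big).
\]
As $L\to\infty$, the right-hand side tends to $\comp(g(q))$ by Lemma~\ref{lem:prod}.
\end{prf}

For $w\in H_\C$ put $G_w=[\comp^*w]\in\qMZ\otimes\C\subset\C[[q]]$. If $w\in\Fil_kH_\C$ has the component $w_k$ in degree $k$, then Theorem~\ref{thm:limit} gives
\begin{equation}\label{eq:top}
G_{w_k}(q)=\lim_{n\to\infty}\eps^k\,[w](q_n).
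\end{equation}

\begin{ex}\label{ex:G}
Let $w$ be the coefficient of $x^{k-1}y$, where $k\geq2$. Modulo length $2$ we have $\iota(y)\equiv2\pi iy$. Hence $G_w=\zeta(k)+(2\pi i)^k[k]$. For even $k$ this equals $(2\pi i)^k\widetilde G_k$.
\end{ex}

Let $I\subset H_\Q$ be the kernel of $w\mapsto[w]$. It is the space of all linear relations between admissible brackets.

\begin{cor}\label{cor:graded}
The subspace $(\comp^*)^{-1}(I\otimes\C)$ of $H_\C$ is graded. If $\mathcal E_k$ denotes the span of the $G_w$ with $w$ homogeneous of degree $k$, then
\[
\qMZ\otimes\C=\bigoplus_{k\geq0}\mathcal E_k,\qquad \mathcal E_k\cdot\mathcal E_{k'}\subset\mathcal E_{k+k'} .
\]
\end{cor}

\begin{prf}
Let $I'$ be the graded space spanned by the top-degree components of the elements of $I$. By \eqref{eq:top} we have $\comp^*(I'\otimes\C)\subset I\otimes\C$. The spaces $I'\cap\Fil_k$ and $I\cap\Fil_k$ have the same dimension, and $\comp^*$ is an automorphism of $\Fil_kH_\C$. So the inclusion is an equality. This proves the first assertion and the direct sum decomposition.

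Let $w,w'$ be homogeneous of degrees $k,k'$. By Lemma~\ref{lem:ring}, $[w][w']=[w'']$ for some $w''\in\Fil_{k+k'}H_\C$. Then \eqref{eq:top} gives $G_wG_{w'}=G_{w''_{k+k'}}$.
\end{prf}

\section{The action of the Galois group}\label{sec:galois}

We recall what we need about the category $\mathrm{MT}(\Z)$ of mixed Tate motives over $\Z$. We use the standard tangential base points of $X$ at $0$ and $1$, and compose paths from right to left. Let $\mathrm{dch}$ be the straight path from $0$ to $1$. Let $a$ and $c$ be the positive loops around $0$ and $1$, based at $0$. We identify $m\in\A$ with the combination of paths $\mathrm{dch}\cdot m$. The local monodromy at $0$ is then right multiplication by $a$, and the one at $1$ is left multiplication by $c$. So $\M$ is the module of coinvariants for both.

\begin{thm}[\cite{D}, \cite{DG}, \cite{I2}]\label{thm:known}
\leavevmode
\begin{enumerate}[i)]
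\item The unipotent fundamental groupoid of $X$ on these base points, with its local monodromies, is defined in $\mathrm{MT}(\Z)$. In particular $\Fil_kH_\Q$ is the Betti realisation of an object of $\mathrm{MT}(\Z)$, compatibly in $k$.
\item The comparison with the de Rham realisation is given by the regularised holonomy of \eqref{eq:KZ}, that is, by $\comp$. The piece $F^k\cap W_{2k}$ of the mixed Hodge--Tate structure on $H_\C$ is the image under $\comp^*$ of the elements of degree $k$.
\item In the $p$-adic realisation, $\sigma\in G_\Q$ acts on $\M_{\Q_p}$ by
\begin{equation}\label{eq:action}
\sigma m=f_\sigma\cdot\theta_\sigma(m),\qquad\theta_\sigma(a)=a^{\chi(\sigma)},\qquad\theta_\sigma(c)=f_\sigma^{-1}c^{\chi(\sigma)}f_\sigma .
\end{equation}
Here $\theta_\sigma$ is a continuous algebra automorphism, and $f_\sigma$ lies in the closed commutator subgroup of the free pro-$p$ group on $a,c$.
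\item The Hodge realisation of $\mathrm{MT}(\Z)$ is fully faithful, and its essential image is closed under subobjects \cite[Proposition 2.14]{DG}.
\end{enumerate}
\end{thm}

Part iv) rests on the injectivity of Borel's regulator. In this notation, $\Gal(\overline\Q/\Omega_p)$ consists of the $\sigma$ with $\chi(\sigma)=1$ and $f_\sigma=1$.

\begin{prop}\label{prop:motive}
The algebra $\qMZ$ is the Betti realisation of an algebra in the category of ind-objects of $\mathrm{MT}(\Z)$, and $[\,\cdot\,]:H_\Q\to\qMZ$ is the realisation of a morphism.
\end{prop}

\begin{prf}
By Corollary~\ref{cor:graded} and Theorem~\ref{thm:known} ii), the complexification of the rational subspace $I\cap\Fil_k$ is the sum of its intersections with the pieces $F^j\cap W_{2j}$. So $I\cap\Fil_k$ is a mixed Hodge substructure. By Theorem~\ref{thm:known} iv) it is the realisation of a submotive. Hence $\Fil_k\qMZ$ is the realisation of the quotient motive, and its Hodge--Tate pieces are the $\mathcal E_j$ with $j\leq k$.

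The multiplication $\Fil_k\qMZ\otimes\Fil_{k'}\qMZ\to\Fil_{k+k'}\qMZ$ is defined over $\Q$ and respects these pieces, by Corollary~\ref{cor:graded}. It is therefore a morphism of mixed Hodge structures, and by full faithfulness it is motivic. The same holds for the unit.
\end{prf}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:A} i) and ii)}]
We pass to $p$-adic realisations in Proposition~\ref{prop:motive}. The transpose of \eqref{eq:action} then preserves $I\otimes\Q_p$ and induces an algebra automorphism of $\qMZ\otimes\Q_p\subset\Q_p[[q]]$. The free pro-$p$ group on $a,c$ is contained in $\A_{\Z_p}^\times$, so this transpose preserves $H_{\Z_p}$. Hence the automorphism preserves $R_p=[H_{\Z_p}]$. This proves i).

Formula \eqref{eq:action} multiplies a word of degree $k$ by $\chi(\sigma)^k$, up to words of higher degree. This gives the statement on the weight filtration. For even $k$, Example~\ref{ex:G} shows that $\widetilde G_k$ is a rational element of $\mathcal E_k$. So it spans a submotive isomorphic to $\Q(-k)$, and $\widetilde G_k|\sigma=\chi(\sigma)^k\widetilde G_k$. These series generate the quasi-modular forms.
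\end{proof}

We can make the action explicit in length one. Since $f_\sigma$ lies in the closed commutator subgroup, its part of length $0$ is $1$. Define $\mu_\sigma\in\Z_p[[t]]$ and $\kappa_k(\sigma)\in\Q_p$ by
\[
f_\sigma\equiv1+\mu_\sigma(a)\,y\quad\text{modulo $\A t$ and length $2$},\qquad
\mu_\sigma(e^x)=\sum_{k}\kappa_k(\sigma)x^{k-1}.
\]
We abbreviate $\chi=\chi(\sigma)$. Modulo length $2$, formula \eqref{eq:action} reads
\begin{equation}\label{eq:lenone}
\sigma\big(1+m_1(a)y\big)\equiv1+\big(\chi\,m_1(a^\chi)+\mu_\sigma(a)\big)y .
\end{equation}
It follows that
\[
[k]\,|\,\sigma=\chi^k[k]+\kappa_k(\sigma)\qquad(k\geq2).
\]
For even $k$, comparison with $\widetilde G_k|\sigma=\chi^k\widetilde G_k$ gives $\kappa_k(\sigma)=(\chi^k-1)\beta_k$. Summing over even $k$, we recover the known identity
\begin{equation}\label{eq:bern}
\mu_\sigma(a)-\mu_\sigma(a^{-1})=\frac1{a-1}-\frac{\chi}{a^\chi-1}+\frac{1-\chi}2 .
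\end{equation}

\begin{ex}
\leavevmode
\begin{enumerate}[i)]
\item Let $\chi(\sigma)=1$. For odd $k\geq3$, the character $\kappa_k$ is a multiple of the $k$-th Soul\'e character (see \cite{I2}). So $\sigma$ shifts the odd divisor sum series $[k]$ by a constant that is defined by cyclotomic units.

In higher length the action does more than add constants. We have $\kappa_2(\sigma)=0$, and the part of $f_\sigma$ of degree $3$ and length $1$ is $\kappa_3(\sigma)(x^2y-2xyx+yx^2)$. This gives
\[
[3,2]\,|\,\sigma=[3,2]+3\kappa_3(\sigma)\,[2]+\text{constant}.
\]
\item Complex conjugation has $\chi=-1$ and $f_\sigma=1$. It acts by $x\mapsto-x$ and $y\mapsto-y/(1-y)$. Thus $[k]\mapsto(-1)^k[k]$, $[2,2]\mapsto[2,2]$ and $[3,1]\mapsto[3,1]-[3]$. One checks directly that this preserves the relation
\[
[4]=2[2,2]-2[3,1]+[3]-\tfrac13[2]
\]
from \cite{BK}.
\end{enumerate}
\end{ex}

\begin{rem}
Since $\mathcal{BD}$ is the polynomial ring in $[1]$ over $\qMZ$, the rule $[1]\,|\,\sigma=\chi(\sigma)[1]$ extends the action to the whole algebra $\mathcal{BD}\otimes\Q_p$ of bi-brackets.
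\end{rem}

\section{Brackets modulo $p$ as a Galois cover}\label{sec:cover}

Recall that $\Pi=\Gal(\Omega_p/\Q(\mu_{2p}))$. On this group $\chi$ takes values in the torsion-free group $1+2p\Z_p$.

\begin{lem}\label{lem:free}
Let $\F$ be a field of characteristic $p$, and let $m\in\M_\F$ have constant term $1$. If $\sigma\in\Pi$ fixes $m$, then $\sigma=1$.
\end{lem}

\begin{prf}
We first show that $\chi=\chi(\sigma)$ equals $1$. Write $m\equiv1+m_1(a)y$ modulo length $2$. The series $m_1\in\F[[t]]$ is defined up to a constant. By \eqref{eq:lenone},
\[
m_1(a)=m_1(a^\chi)+\mu_\sigma(a)+\text{constant}.
\]
Together with the reduction of \eqref{eq:bern} modulo $p$, this shows that
\[
r(a)=m_1(a)-m_1(a^{-1})-\frac1{a-1}\in\F((t))
\]
satisfies $r(a^\chi)=r(a)+\text{constant}$. Iterating $p$ times, we find that $r$ is fixed by $a\mapsto a^{\chi^p}$. But $1/r$ is a uniformiser of $\F((t))$, so this substitution is the identity. Hence $\chi^p=1$, and therefore $\chi=1$.

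Now suppose that $f_\sigma\neq1$. The free pro-$p$ group embeds into $\A_\F^\times$. So in $\A_\F$ we have $f_\sigma=1+\phi+(\text{terms of higher degree})$, with $\phi\neq0$ homogeneous of some degree $d$ in $t,y$. The automorphism $\theta_\sigma$ fixes $t$ and changes $y$ only in degrees $>d$. Hence $\sigma m-m\equiv\phi$ modulo degrees $>d$. As $\sigma m=m$, the coefficient in $\phi$ of every word that begins with $t$ and ends with $y$ is zero. The coefficients of $t^d$ and $y^d$ are zero too, because $f_\sigma$ lies in the closed commutator subgroup.

Being the leading term of a group-like element, $\phi$ is primitive for the coproduct in which $t$ and $y$ are primitive. So it pairs to zero with the shuffle product of any two non-empty words.

Let $w$ begin with $t$ and end with $y$, and let $j\geq1$. The shuffle of $w$ and $t^j$ is $wt^j$ plus words that begin with $t$ and end with fewer than $j$ letters $t$. By induction on $j$, all words that begin with $t$ have coefficient zero in $\phi$.

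Now let $w$ be any word that begins with $t$, and let $i\geq1$. The shuffle of $y^i$ and $w$ is $y^iw$ plus words that begin with fewer than $i$ letters $y$. By induction on $i$ we get $\phi=0$, a contradiction.
\end{prf}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:B}}]
The ring $S$ is the union of the images of the modules $\Fil_kH_{\Z/p^e}$. These are finite and $\Pi$-stable, so every element of $S$ has an open stabiliser.

Let $\xi:S\to\F$ be a ring homomorphism to a field. It defines an element $m_\xi\in\M_\F$ with constant term $1$ by $\langle m_\xi,w\rangle=\xi([w])$. The homomorphism $\sigma\xi:F\mapsto\xi(F|\sigma)$ defines the element $\sigma m_\xi$. By Lemma~\ref{lem:free}, the group $\Pi$ therefore acts freely on $\operatorname{Hom}(S,\F)$.

Let $U\subset\Pi$ be open and normal, and let $\F$ be algebraically closed. Suppose that $\sigma\in\Pi$ fixes a homomorphism $\xi_0:S^U\to\F$. The ring $S$ is integral over $S^U$, so $\xi_0$ extends to some $\xi:S\to\F$. Any two extensions differ by an element of $U$. For finite groups this is \cite[V, \S2.2]{Bo}, and the profinite case follows by compactness. Hence $\sigma\xi=u\xi$ for some $u\in U$, and by freeness $\sigma=u$.

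Thus $\Pi/U$ acts on $S^U$ with trivial inertia group at every maximal ideal. By \cite[Theorem 1.3]{CHR}, the ring $S^U$ is then finite \'etale and Galois over $S^\Pi$ with group $\Pi/U$, and
\[
S^U\otimes_{S^\Pi}S^U\cong C(\Pi/U,S^U).
\]
The direct limit over $U$ gives the last assertion.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:A} iii)}]
By \eqref{eq:action}, the group $\Gal(\overline\Q/\Omega_p)$ acts trivially. Conversely, suppose that $\sigma$ acts trivially on $R_p$. The formulas for $[2]|\sigma$ and $[3]|\sigma$ give $\chi^2=\chi^3=1$. So $\chi=1$, and the image of $\sigma$ in $\Gal(\Omega_p/\Q)$ lies in $\Pi$. It fixes the constant term homomorphism $R/pR\to\F_p$, and so it is trivial by the freeness just proved.
\end{proof}

\begin{cor}
\leavevmode
\begin{enumerate}[i)]
\item For every locally constant function $\psi:\Pi\to\Z/p^e\Z$ there is an $F\in R$ such that, for all $\sigma\in\Pi$, the constant term of $F|\sigma$ is congruent to $\psi(\sigma)$ modulo $p^e$.
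\item For odd $p$, the ring $R_p$ has a grading by $\Z/(p-1)\Z$ in which a quasi-modular form of weight $k$ has degree $k$.
\end{enumerate}
\end{cor}

\begin{prf}
i) By Theorem~\ref{thm:B} we can write $\psi(\sigma)=\sum_iF_i\cdot(F_i'|\sigma)$ in $S$, with $F_i,F_i'\in R$. Take constant terms, and put $F=\sum_iF_i(0)F_i'$.

ii) The group $\Pi$ is a normal pro-$p$ subgroup of $\Gal(\Omega_p/\Q)$ with quotient $\F_p^\times$, so it has a complement. Decompose $R_p$ into the eigenspaces of this complement, and use Theorem~\ref{thm:A} ii).
\end{prf}

\begin{rem}\label{rem:open}
Theorem~\ref{thm:B} concerns the ring $R/p^eR$. We do not claim that its map to $(\Z/p^e\Z)[[q]]$ is injective, because an element of $\qMZ$ with integer coefficients need not a priori lie in $R$. For modular forms, the diamond operators preserve all $p$-integral $q$-expansions \cite{K}. It remains open whether the action of $G_\Q$ likewise preserves $(\qMZ\otimes\Q_p)\cap\Z_p[[q]]$.
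\end{rem}

\end{document}
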